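\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amsfonts,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\nh}{NH}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Seq}{Seq}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\tr}{tr}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
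\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\lot}{\otimes^{\mathbf{L}}}
\newcommand{\ov}{\overline}

\title[On the braiding of 2-Verma modules]{On the braiding of 2-Verma modules and the Lawrence--Krammer--Bigelow representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We lift the braiding on tensor products of Verma modules with generic highest weights to an action of the braid group by derived equivalences, for every simple Lie algebra. For quantum $\slt$ this categorifies the two-parameter Lawrence representations, and in particular the Lawrence--Krammer--Bigelow representation. The proof uses floating dots to compare generic highest weights with large integral ones.
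\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Naisse and Vaz~\cite{NV1,NV2} categorified the Verma modules of quantum $\slt$ by adjoining odd generators, called floating dots, to the nilHecke algebra. The enlarged algebra has a second grading, which records the highest weight. It is free over the symmetric polynomials, and it carries differentials whose homologies are the cyclotomic nilHecke algebras. In this way a quotient which is not flat over the symmetric polynomials is replaced by a dg-algebra which is. In this paper we use this idea to construct actions of braid groups.

\smallskip

For each $k\geq 0$, Lawrence~\cite{Law} defined a representation $L_{r,k}$ of the braid group $\Br_r$, of dimension $\binom{r+k-2}{k}$, which depends on two parameters. The representation $L_{r,1}$ is the reduced Burau representation, and its categorification is due to Khovanov and Seidel~\cite{KS}. The representation $L_{r,2}$ is the Lawrence--Krammer--Bigelow (LKB) representation, which is faithful by the theorems of Bigelow~\cite{Big} and Krammer~\cite{Kra}. As far as we know, it has remained an open problem to categorify it with both of its parameters. By work of Jackson--Kerler~\cite{JK}, Kohno~\cite{Koh} and Martel~\cite{Mar}, $L_{r,k}$ is a space of highest weight vectors in the $r$-th tensor power of the Verma module with generic highest weight $\lambda$. So the problem is to lift the $R$-matrix of two Verma modules to an invertible functor.

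\smallskip

The closest earlier results are the following. Webster~\cite{Web} categorified tensor products of finite-dimensional modules together with their braiding. This reaches the Lawrence representations only at the special values $\lambda=q^N$. A symplectic counterpart of his algebras, for minuscule weights, is developed in~\cite{ADLSZ}. Lacabanne, Naisse and Vaz~\cite{LNV} treated the tensor product of one Verma module for $\slt$ with finite-dimensional modules, and categorified the action of the blob algebra. Dupont and Naisse~\cite{DN} categorified arbitrary tensor products of Verma modules for $\slt$, as the first half of a program whose stated goal is the braiding and the LKB representation. We are not aware that the second half has appeared.

\smallskip

Here we solve the problem, and we do so for every simple Lie algebra $\g$ and all tensor products of parabolic Verma modules with generic parameters. To a weight space $M_\beta$ of such a tensor product we attach a multigraded dg-algebra $\sT$, and to a permutation $w\in S_r$ we attach a dg-bimodule $\sB_w$. We prove that these bimodules are invertible, and that multiplication gives isomorphisms
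\[
\sB_w\lot_{\sT}\sB_{w'}\xrightarrow{\ \cong\ }\sB_{ww'}
\]
whenever the lengths of $w$ and $w'$ add up (Theorem~\ref{thm:action}). They therefore define an action of $\Br_r$ on the category of perfect $\sT$-modules. On the Grothendieck group, which needs no completion, this is the action on $M_\beta$ by $R$-matrices (Theorem~\ref{thm:cat}). For $\g=\slt$, a Verdier quotient categorifies $L_{r,k}$ (Theorem~\ref{thm:lawrence}).

\smallskip

The floating dots enter as follows. They make $\sT$ free over a central polynomial ring $Z$. The same is true of the dg-algebra $\sT^N$ attached to integral highest weights, and $\sT^N$ is quasi-isomorphic to Webster's algebra. The key observation is that, once $N$ is large, $\sT$ and $\sT^N$ have \emph{the same fiber} over the origin of $\operatorname{Spec}Z$. Perfectness, invertibility and the braid relations can all be tested on this fiber. So they pass from Webster's algebra to the fiber, and from the fiber to $\sT$.

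\smallskip

The comparison also gives information about Webster's functors. In a fixed weight space, the minimal complexes attached to a braid have a shape that does not depend on the colors once these are large (Corollary~\ref{cor:stable}). Finally, we obtain a triply graded homology of closed braids with generic color, together with a spectral sequence to each of the $N$-colored theories (Theorem~\ref{thm:annular}).

\begin{rem}
Red strands and braiding bimodules are due to Webster, and his theorem for integral weights, recalled as Theorem~\ref{thm:webster}, is an input to our proof. It is the only place where we use that $\g$ is of finite type. The relations for floating dots and the tight basis come from~\cite{NV2,NV3}. Formality statements of the kind of Proposition~\ref{prop:formal} appear in~\cite{NV2,NV3,LNV,DN,MV}. What is new is the comparison of fibers, and the braiding that it produces.
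\end{rem}

\begin{rem}
The homology in \S\ref{ssec:annular} is an invariant of conjugacy classes of braids. We do not prove invariance under Markov stabilization, and so we do not claim a categorification of the Gukov--Manolescu series~\cite{GM}.
\end{rem}

\section{The dg-algebra $\sR$}

\subsection{Reminders on Verma modules}\label{ssec:verma}

Let $\g$ be a complex simple Lie algebra with simple roots $\alpha_i$, $i\in I$, and put $d_i=(\alpha_i,\alpha_i)/2\in\{1,2,3\}$. We equip $U_q(\g)$ with the coproduct
\[
\Delta(F_i)=F_i\otimes K_i+1\otimes F_i,\qquad \Delta(E_i)=E_i\otimes 1+K_i^{-1}\otimes E_i ,
\]
and we write $U^-$ for the subalgebra generated by the $F_i$.

Fix a finite set $\sL$ of symbols and put $G=\bZ\oplus\bZ\sL$. We write $q^g$ for the element of the group ring $\bZ[G]$ given by $g\in G$, and $\lambda_\ell=q^\ell$ for $\ell\in\sL$. Let
\[
\cO=\bQ(q)[\lambda_\ell^{\pm1}\colon \ell\in\sL],
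\]
and let $\bK$ be its field of fractions.

A \emph{label} is a family $\mu=(\mu_i)_{i\in I}$ with $\mu_i\in\bN_0\sqcup\sL\subset G$. It is \emph{integral} if all $\mu_i$ lie in $\bN_0$. For $\gamma=\sum\gamma_i\alpha_i$ we put $(\gamma,\mu)=\sum d_i\gamma_i\mu_i\in G$. Let $M(\mu)$ be the $\cO\otimes U_q(\g)$-module generated by a vector $v_\mu$, with relations
\[
E_iv_\mu=0,\qquad K_iv_\mu=q^{(\alpha_i,\mu)}v_\mu,\qquad F_i^{\mu_i+1}v_\mu=0\ \text{ if }\mu_i\in\bN_0 .
\]
This is a parabolic Verma module. It is a Verma module if all $\mu_i$ are symbols, and it has finite rank if $\mu$ is integral. As a module over $\cO\otimes U^-$ it is the quotient by the left ideal generated by the above powers of the $F_i$.

The $R$-matrix, divided by its value on $v_\mu\otimes v_{\mu'}$, gives an isomorphism
\[
\check R\colon M(\mu)\otimes M(\mu')\to M(\mu')\otimes M(\mu).
\]
It is the unique homomorphism with $\check R(u\otimes v_{\mu'})=q^{(\gamma,\mu')}v_{\mu'}\otimes u$ for all $u$ of weight $\mu-\gamma$.

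We now fix a multiset $\mathbf m$ of $r\geq1$ labels and an element $\beta=\sum\beta_i\alpha_i$ with $\beta_i\in\bN_0$. We put $k=\sum\beta_i$ and $n=k+r$. Let $M_\beta$ be the direct sum, over the distinct orderings $(\mu^1,\dots,\mu^r)$ of $\mathbf m$, of the weight space of $M(\mu^1)\otimes\dots\otimes M(\mu^r)$ lying $\beta$ below the highest weight. It is a free $\cO$-module of finite rank, and $\Br_r$ acts on it by $\check R$. If the labels are all equal, there is only one summand.

We call elements of $I$ \emph{black letters}, and labels \emph{red letters}. Let $\Seq$ be the set of words $\nu=\nu_1\cdots\nu_n$ containing each $i$ exactly $\beta_i$ times, and whose red letters form $\mathbf m$. A word gives a vector $v_\nu\in M_\beta$ by the rules
\[
v_\emptyset=1,\qquad v_{\nu i}=F_iv_\nu,\qquad v_{\nu\mu}=v_\nu\otimes v_\mu .
\]
These vectors span $M_\beta$, by induction using $u\otimes F_iu'=F_i(u\otimes u')-F_iu\otimes K_iu'$.

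A \emph{specialization} is a map $N\colon\sL\to\bN_0$. It turns labels into integral labels, and it induces homomorphisms $G\to\bZ$ and $\cO\to\bQ(q)$. Different labels that become equal are still regarded as different letters. We write $M^N_\beta$ for the $\bQ(q)$-vector space attached to the specialized labels. We call $N$ \emph{large} if $N(\ell)\geq k$ for all $\ell$. In that case the new relations $F_i^{N(\ell)+1}v=0$ do not affect the weights that occur in $M_\beta$. Hence
\begin{equation}\label{eq:spec}
M_\beta\otimes_{\cO}\bQ(q)\cong M_\beta^N\qquad\text{for large }N,
\end{equation}
compatibly with the vectors $v_\nu$ and with the action of $\Br_r$.

\subsection{Generators and relations}

Let $\Bbbk$ be a field of characteristic $0$. All our dg-algebras have a homological grading, which the differential lowers by one, and an internal grading, which it preserves. Only the homological grading produces signs.

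Fix polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ defining a KLR algebra of type $\g$ over $\Bbbk$, with $Q_{ii}=0$ (see~\cite{KL,Rou}). We extend them to red letters by $Q_{\mu\mu'}=0$ and
\[
Q_{i\mu}(u,v)=Q_{\mu i}(v,u)=t_{i\mu}(u),\qquad
t_{i\mu}(u)=\begin{cases}u^{\mu_i},&\text{if }\mu_i\in\bN_0,\\ 0,&\text{if }\mu_i\in\sL.\end{cases}
\]
For a word $\nu$, let $\delta_{p,l}(\nu)$ be $1$ if $\nu_p$ and $\nu_l$ are the same black letter, and $0$ otherwise.

\begin{defn}\label{def:R}
The algebra $\sR=\sR_\beta$ is generated by orthogonal idempotents $e(\nu)$, $\nu\in\Seq$, with sum $1$, and by $x_1,\dots,x_n$, $\psi_1,\dots,\psi_{n-1}$ and $\omega$. The $x_p$ commute with each other and with the $e(\nu)$, and $x_pe(\nu)=0$ if $\nu_p$ is red. We have $\psi_pe(\nu)=e(s_p\nu)\psi_p$, and $\psi_p\psi_l=\psi_l\psi_p$ for $|p-l|>1$. Furthermore,
\begin{gather}
(\psi_px_l-x_{s_p(l)}\psi_p)e(\nu)=
\begin{cases}-\delta_{p,p+1}(\nu)e(\nu),& l=p,\\ \phantom{-}\delta_{p,p+1}(\nu)e(\nu),&l=p+1,\\ \phantom{-}0,&\text{otherwise,}\end{cases}\label{eq:dot}\\[1ex]
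\psi_p^2e(\nu)=Q_{\nu_p\nu_{p+1}}(x_p,x_{p+1})e(\nu),\label{eq:quad}\\[1ex]
\begin{split}
(\psi_{p+1}\psi_p\psi_{p+1}&-\psi_p\psi_{p+1}\psi_p)e(\nu)\\
&=\delta_{p,p+2}(\nu)\frac{Q_{\nu_p\nu_{p+1}}(x_p,x_{p+1})-Q_{\nu_p\nu_{p+1}}(x_{p+2},x_{p+1})}{x_p-x_{p+2}}e(\nu).
\end{split}\label{eq:braid}
\end{gather}
Let $e_\bullet$ be the sum of the $e(\nu)$ with $\nu_1$ black. The \emph{floating dot} $\omega$ commutes with the $e(\nu)$, the $x_p$, and the $\psi_p$ for $p\geq2$, and it satisfies
\begin{equation}\label{eq:omega}
\omega e_\bullet=\omega,\qquad \omega^2=0,\qquad \omega\psi_1\omega\psi_1+\psi_1\omega\psi_1\omega=0 .
\end{equation}
We put $\omega$ in homological degree $1$ and the other generators in degree $0$, and we set $d(\omega)=e_\bullet$.
\end{defn}

The differential is well defined. Indeed, the Leibniz rule sends the left side of the last relation in~\eqref{eq:omega} to
\[
[e_\bullet,\psi_1\omega\psi_1]+[\psi_1e_\bullet\psi_1,\omega].
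\]
This is zero, because $\psi_1\omega\psi_1$ commutes with the $e(\nu)$, and $\psi_1e_\bullet\psi_1$ is a polynomial in the $x_p$ and the $e(\nu)$. The other relations are immediate.

As usual we picture elements of $\sR$ as diagrams, with $x_p$ a dot and $\psi_p$ a crossing. The generator $\omega$ is a tight floating dot next to a black leftmost strand. The internal grading is by $G$. A dot on a strand labeled $i$ has degree $2d_i$. A crossing of $i$ with $j$ has degree $-(\alpha_i,\alpha_j)$, and a crossing of $i$ with $\mu$ has degree $(\alpha_i,\mu)$. Crossings of two red strands and floating dots have degree $0$.

\subsection{The tight basis}

Let $W_n$ be the group of signed permutations of $\{1,\dots,n\}$, with Coxeter generators $s_0,s_1,\dots,s_{n-1}$, where $s_0$ changes the sign of $1$. We write $|u|$ for the length of $u$. Put $\psi_0=\omega$. For each $u\in W_n$ we choose a reduced word, and we let $\psi_u$ be the corresponding product. Its homological degree is the number of $p$ with $u(p)<0$. We call $u$ \emph{admissible} for $\nu$ if $u(p)>0$ whenever $\nu_p$ is red.

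\begin{prop}\label{prop:basis}
The elements $\psi_ux^ae(\nu)$ form a basis of $\sR$, where $u$ is admissible for $\nu$ and $x^a$ is a monomial in the $x_p$ with $\nu_p$ black. This remains true if $\Bbbk$ is replaced by a commutative $\Bbbk$-algebra, and the $t_{i\mu}$ by arbitrary polynomials over that algebra.
\end{prop}

\begin{proof}
Filter $\sR$ by the number of factors $\psi_0,\dots,\psi_{n-1}$. In the associated graded algebra the dots can be moved to the right, the $\psi_p$ square to zero, and they satisfy the braid relations of $W_n$ up to sign. So non-reduced words vanish there, and two reduced words for $u$ agree up to sign. If $u$ is not admissible for $\nu$, then $\psi_ue(\nu)=0$ by the first relation in~\eqref{eq:omega}. Thus the given elements span.

For linear independence we may deform the algebra, since the property of being a basis survives specialization. We take the coefficients of the $t_{i\mu}$ to be indeterminates, and we put $Q_{\mu\mu'}=y^2$ for another indeterminate $y$. The spanning argument is unchanged. For each $\nu$, let $K_\nu$ be the field of rational functions in these indeterminates and in the $x_p$ with $\nu_p$ black. Let $\Lambda_\nu$ be the exterior algebra over $K_\nu$ on generators $\eta_p$, again for $\nu_p$ black. Form the skew group algebra
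\[
\mathcal S=\Bigl(\bigoplus_\nu\Lambda_\nu e(\nu)\Bigr)\rtimes S_n ,
\]
where $S_n$ permutes the positions.

For every pair of letters $a,b$ which are not the same black letter, choose a nonzero polynomial $P_{ab}$, in such a way that $P_{ab}(u,v)P_{ba}(v,u)=Q_{ab}(u,v)$. For two red letters we take $P_{ab}=y$. Send $\omega$ to $\eta_1e_\bullet$, and
\[
\psi_pe(\nu)\longmapsto
\begin{cases}(x_p-x_{p+1})^{-1}(s_p-1)e(\nu),&\text{if }\delta_{p,p+1}(\nu)=1,\\
s_pP_{\nu_p\nu_{p+1}}(x_p,x_{p+1})e(\nu),&\text{otherwise.}\end{cases}
\]
The relations without $\omega$ hold by the usual computation for the polynomial representation of a KLR algebra~\cite[\S3.2]{Rou}. Among the others, only the last relation in~\eqref{eq:omega} needs a check, and only when $\nu_1$ and $\nu_2$ are black. If they are different, then $\psi_1\omega\psi_1e(\nu)$ maps to $Q_{\nu_1\nu_2}(x_1,x_2)\eta_2e(\nu)$, which anticommutes with $\eta_1$. If they are equal, write $\partial$ for the image of $\psi_1$. Then $\eta_1\partial\eta_1=\zeta s_1$, where $\zeta=(x_1-x_2)^{-1}\eta_1\eta_2$ is invariant under $s_1$. The relation becomes $\zeta(s_1\partial+\partial s_1)=0$, which is true. So we have a homomorphism to $\mathcal S$.

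For $u$ admissible for $\nu$, let $\hat u\in\mathcal Se(\nu)$ be the underlying permutation of $u$ times the product of the $\eta_p$ with $u(p)<0$. These elements form a basis of $\mathcal Se(\nu)$ as a right $K_\nu$-vector space. Expanding the image of $\psi_ue(\nu)$ gives a nonzero multiple of $\hat u$, plus terms coming from proper subwords. The latter are multiples of elements $\hat u'$ with $|u'|<|u|$. Linear independence follows.
\end{proof}

Let $Z\subset\sR$ be the ring of polynomials in the dots which are symmetric in the dots of each color. It is central, it is a polynomial ring in $k$ variables of positive degree, and we write $Z_+$ for its augmentation ideal. By Proposition~\ref{prop:basis}, $\sR$ is a complex of free $Z$-modules of finite rank, concentrated in homological degrees $0,\dots,k$.

Numbering the red strands from left to right, each diagram determines a permutation $w\in S_r$. The relations and the differential preserve $w$, and so
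\[
\sR=\bigoplus_{w\in S_r}\sB_w,\qquad \sB_w\sB_{w'}\subset\sB_{ww'} .
\]

\begin{defn}
We define the dg-algebra $\sT=\sT_\beta$ to be $\sB_1$. The $\sT$-bimodules $\sB_w$ are the \emph{braiding bimodules}.
\end{defn}

The relations are also homogeneous for the number of crossings between red strands. By Proposition~\ref{prop:basis}, this number is $|w|$ on $\sB_w$. In particular $\sB_w\sB_{w'}=0$ unless $|ww'|=|w|+|w'|$.

\subsection{Integral labels}

For a specialization $N$ we write $\sR^N$, $\sT^N$ and $\sB_w^N$ for the objects attached to the specialized labels. They are graded by $\bZ$. The algebra $H_0(\sR^N)$ is spanned by the diagrams without floating dots, modulo those in which a black strand is somewhere the leftmost one. Therefore
\[
T^N=H_0(\sT^N)\qquad\text{and}\qquad \fB^N_w=H_0(\sB_w^N)
\]
are Webster's tensor product algebra, summed over the orderings of the labels, and his braiding bimodules.

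We let $q^g$ act on Grothendieck groups by raising the internal degree by $g$. With this convention, and with red crossings in degree zero, the results we need from~\cite[Chapters 4 and 6]{Web} read as follows.

\begin{thm}[Webster]\label{thm:webster}
The algebra $T^N$ is finite-dimensional, and the following hold.
\begin{enumerate}
\item The Grothendieck group of graded projective $T^N$-modules, tensored with $\bQ(q)$, is isomorphic to $M_\beta^N$ via $[T^Ne(\nu)]\mapsto v_\nu$.
\item If $|ww'|=|w|+|w'|$, multiplication induces an isomorphism $\fB^N_w\lot_{T^N}\fB^N_{w'}\cong\fB^N_{ww'}$.
\item Each $\fB_w^N$ is a two-sided tilting module, that is, $\fB_w^N\lot_{T^N}-$ is a derived equivalence. For $w=s_a$ it induces on $M^N_\beta$ the map $\check R$ on the factors $a$ and $a+1$.
\end{enumerate}
\end{thm}

\begin{prop}\label{prop:formal}
For every specialization $N$, the projection $\sR^N\to H_0(\sR^N)$ is a quasi-isomorphism.
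\end{prop}

\begin{proof}
Each $H_j(\sR^N)$ is finitely generated over $Z$, and the action of $Z$ factors through the finite-dimensional algebra $T^N$. So $\sR^N$ is a complex of length at most $k$ of free modules over a polynomial ring in $k$ variables, and its homology has finite length. By the acyclicity lemma of Peskine and Szpiro~\cite{PS}, such a complex is exact in positive degrees.
\end{proof}

\subsection{The central fiber}

Put $\ov\sR=\sR/Z_+\sR$, and define $\ov\sT$ and $\ov\sB_w$ in the same way. Since $\sR$ is free over $Z$, these are also the derived reductions.

\begin{prop}\label{prop:fiber}
If $N$ is large, then $\ov\sR=\ov{\sR^N}$ as dg-algebras, compatibly with the decompositions over $S_r$. The internal grading on the right is obtained from the one on the left through $G\to\bZ$.
\end{prop}

\begin{proof}
Both sides have the same generators and the same differential. Their relations differ only in the right sides of~\eqref{eq:quad} and~\eqref{eq:braid}, for a black letter $i$ next to a red letter with $\mu_i=\ell\in\sL$. These right sides are zero in $\sR$. In $\sR^N$ they are of the form
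\[
x_p^{N(\ell)}e(\nu)\qquad\text{and}\qquad h_{N(\ell)-1}(x_p,x_{p+2})e(\nu),
\]
where $h_c$ is the complete symmetric polynomial and the variables belong to strands labeled $i$. In the coinvariant algebra of $S_m$, the polynomial $h_c$ in $s$ of the variables vanishes as soon as $c>m-s$. We have $N(\ell)\geq k\geq\beta_i$. So both right sides lie in the ideal generated by $Z_+$, and this uses only the relations among the $x_p$ and the $e(\nu)$. Hence the two presentations agree modulo $Z_+$.
\end{proof}

\section{Categorical braid group action}\label{sec:action}

\subsection{Reduction to the central fiber}

For a graded dg-algebra $S$ we write $\cD(S)$ for the derived category of graded dg-modules, and $\cD^c(S)$ for the subcategory of perfect ones. The notations $\RHom$ and $\Ext$ include morphisms of all degrees.

In this subsection $Z$ can be any graded polynomial ring over $\Bbbk$ whose finitely many variables have positive degree, for some total order on the grading group $G$. Let $S$ be a graded dg-algebra over $Z$ which is free of finite rank as a $Z$-module and lives in non-negative homological degrees. We call a complex of graded $Z$-modules \emph{finite} if its homology is bounded below and finitely generated in each homological degree. We put $\ov X=X\lot_Z\Bbbk$.

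By Nakayama's lemma, the graded simple $H_0(S)$-modules are killed by $Z_+$. So they are the graded simple modules of the finite-dimensional algebra $H_0(\ov S)$. Up to shift, these are in bijection with its ungraded simple modules~\cite{GG}. We simply call them the \emph{simples}.

The following lemma collects standard facts.

\begin{lem}\label{lem:reduction}
\leavevmode
\begin{enumerate}
\item A morphism of finite complexes is a quasi-isomorphism if and only if its reduction is.
\item If $X$ and $Y$ are finite dg-modules, then $X\lot_SY$ is finite, with reduction $\ov X\lot_{\ov S}\ov Y$. If $X$ is perfect, then $\RHom_S(X,Y)$ is finite, with reduction $\RHom_{\ov S}(\ov X,\ov Y)$.
\item A finite dg-module $X$ is perfect if and only if $\Ext_{\ov S}(\ov X,L)$ is finite-dimensional for every simple $L$. In particular, $X$ is perfect if and only if $\ov X$ is.
\item The group $K_0(\cD^c(S))$ is free over $\bZ[G]$. A basis is given by the indecomposable summands of $S$ in $\cD(S)$, up to shift, and these are indexed by the simples. Reduction induces an isomorphism $K_0(\cD^c(S))\cong K_0(\cD^c(\ov S))$.
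\end{enumerate}
\end{lem}

\begin{proof}
For (1), suppose the cone $C$ is not acyclic, and let $H_j(C)$ be its lowest nonzero homology. Then $H_j(\ov C)=H_j(C)/Z_+H_j(C)$, which is nonzero by Nakayama's lemma.

Since $Z$ is Noetherian, a finite dg-module has a bounded below semifree resolution with finitely many generators in each homological degree. This gives the first claim in (2). The second is clear for $X=S$, and hence holds for perfect $X$.

For (3), adjunction gives $\Ext_S(X,L)=\Ext_{\ov S}(\ov X,L)$, and this is finite-dimensional if $X$ is perfect. Conversely, suppose $X\neq0$, and let $H_j(X)$ be its lowest nonzero homology. Choose a summand $P$ of a finite sum of internal shifts of $S$, and a map $P[j]\to X$ that induces a projective cover of $H_j(X)$ over $H_0(S)$. The cone $X'$ is finite, with homology in degrees greater than $j$. For every simple $L$, the long exact sequence identifies $\Ext_S(X',L)$ with the part of $\Ext_S(X,L)$ in cohomological degrees greater than $j$. The part in degree $j$ is nonzero for some $L$. So $X$ is perfect, by induction on $\sum_L\dim\Ext_S(X,L)$.

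For (4), note that $\cD^c(S)$ is a Krull--Schmidt category in which the sums of summands of internal shifts of $S$ form a silting subcategory. Its Grothendieck group is therefore free on the indecomposable objects of this subcategory~\cite[Theorem 2.27]{AI}. The functor $H_0$ matches them with the indecomposable graded projective $H_0(S)$-modules, and so with the graded simples. Reduction preserves this indexing.
\end{proof}

\subsection{The braiding functors}

We return to the dg-algebra $\sT$, and define
\[
\bB_w=\sB_w\lot_\sT-\ \colon\ \cD(\sT)\to\cD(\sT).
\]

\begin{thm}\label{thm:action}
The functors $\bB_w$ are equivalences, and they preserve $\cD^c(\sT)$. If $|ww'|=|w|+|w'|$, multiplication induces an isomorphism $\bB_w\bB_{w'}\cong\bB_{ww'}$. These isomorphisms define an action of $\Br_r$ on $\cD(\sT)$ and on $\cD^c(\sT)$, in which $\sigma_a$ acts by $\bB_{s_a}$.
\end{thm}

\begin{proof}
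Consider the following three properties of $\sR=\bigoplus_w\sB_w$.
\begin{enumerate}
\item[(i)] Each $\sB_w$ is perfect as a left $\sT$-module and as a right $\sT$-module.
\item[(ii)] The maps $\sT\to\RHom_\sT(\sB_w,\sB_w)$ and $\sT\to\RHom_{\sT^{\mathrm{op}}}(\sB_w,\sB_w)$, given by the right and the left action, are quasi-isomorphisms.
\item[(iii)] If $|ww'|=|w|+|w'|$, the multiplication map $\sB_w\lot_\sT\sB_{w'}\to\sB_{ww'}$ is a quasi-isomorphism.
\end{enumerate}
They also make sense for $\ov\sR$, $\sR^N$ and $\ov{\sR^N}$. We claim that they hold for $\sR$ if and only if they hold for $\ov\sR$. For (i) this is Lemma~\ref{lem:reduction}(3). Granting (i), the maps in (ii) and (iii) are $Z$-linear maps of finite complexes, and by Lemma~\ref{lem:reduction}(2) their reductions are the corresponding maps for $\ov\sR$. So the claim follows from Lemma~\ref{lem:reduction}(1). In the same way, the properties hold for $\sR^N$ if and only if they hold for $\ov{\sR^N}$.

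Now choose a large $N$. By Theorem~\ref{thm:webster}, the properties hold for $H_0(\sR^N)$. By Proposition~\ref{prop:formal} they hold for $\sR^N$, and hence for $\ov{\sR^N}$. This is $\ov\sR$ by Proposition~\ref{prop:fiber}. The change of internal grading does not matter: this is clear for (ii) and (iii), and for (i) it follows from the criterion in Lemma~\ref{lem:reduction}(3). So the properties hold for $\ov\sR$, and therefore for $\sR$.

By (i) and (ii) we have isomorphisms of bimodules
\[
\RHom_\sT(\sB_w,\sT)\lot_\sT\sB_w\cong\sT\cong\sB_w\lot_\sT\RHom_{\sT^{\mathrm{op}}}(\sB_w,\sT).
\]
Thus $\bB_w$ is an equivalence, and it preserves the compact objects. The isomorphisms given by (iii) are associative, because $\sR$ is associative. By Deligne's theorem~\cite{Del}, a family of equivalences indexed by $S_r$, with associative isomorphisms for the products in which lengths add up, extends to an action of $\Br_r$.
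\end{proof}

For a braid $b$ we write $\sB_b$ for the corresponding derived tensor product of the $\sB_{s_a}$ and their inverses, and $\bB_b$ for the functor. By (iii), the bimodule $\sB_b$ depends only on $b$, up to isomorphism in the derived category of bimodules. The same notation applies to $\sT^N$. By Lemma~\ref{lem:reduction}(2) and Proposition~\ref{prop:fiber},
\begin{equation}\label{eq:braidfiber}
\ov{\sB_b}\cong\ov{\sB^N_b}\qquad\text{for every braid $b$ and every large $N$.}
\end{equation}

Adding a black strand labeled $i$ on the right gives a homomorphism of dg-algebras $\sR_\beta\to e_i\sR_{\beta+\alpha_i}e_i$, where $e_i$ is the sum of the idempotents whose word ends in $i$. We define
\[
\F_i=\sT_{\beta+\alpha_i}e_i\lot_{\sT_\beta}-\ \colon\ \cD(\sT_\beta)\to\cD(\sT_{\beta+\alpha_i}).
\]
It sends $\sT_\beta e(\nu)$ to $\sT_{\beta+\alpha_i}e(\nu i)$, so it preserves perfect modules.

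\begin{prop}\label{prop:F}
There are isomorphisms of functors $\F_i\bB_b\cong\bB_b\F_i$ for all $b\in\Br_r$.
\end{prop}

\begin{proof}
It is enough to treat the $\bB_w$. Choose reduced words in $W_{n+1}$ compatibly with the decomposition $W_{n+1}=\bigsqcup_yyW_n$, where $y$ runs over the minimal coset representatives. By Proposition~\ref{prop:basis}, $\sR_{\beta+\alpha_i}e_i$ is free as a right $\sR_\beta$-module on the elements $\psi_yx_{n+1}^ce_i$, $c\geq0$. In these elements only the last black strand crosses other strands, so they lie in $\sT_{\beta+\alpha_i}$. Thus $\sT_{\beta+\alpha_i}e_i$ is free over $\sT_\beta$ on generators of non-negative homological degree, and so it is semifree. Moreover, multiplication is an isomorphism
\[
\sT_{\beta+\alpha_i}e_i\otimes_{\sT_\beta}\sB_w\xrightarrow{\ \cong\ }\sB_we_i=\sB_w\otimes_{\sT_{\beta+\alpha_i}}\sT_{\beta+\alpha_i}e_i .
\]
Both tensor products are already derived, which proves the claim.
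\end{proof}

By adjunction, the braid functors also commute with the restriction functors, which are right adjoint to the $\F_i$. These do not preserve perfect modules in general, and we will not need them.

\subsection{The categorification theorem}

\begin{thm}\label{thm:cat}
The group $K_0(\cD^c(\sT))$ is a free $\bZ[G]$-module of finite rank, and there is an isomorphism
\[
K_0(\cD^c(\sT))\otimes_{\bZ[G]}\bK\ \cong\ M_\beta\otimes_\cO\bK,\qquad [\sT e(\nu)]\mapsto v_\nu .
\]
Under this isomorphism $\F_i$ acts as $F_i$, and $\bB_{s_a}$ acts as $\check R$ on the factors $a$ and $a+1$.
\end{thm}

\begin{proof}
Freeness is Lemma~\ref{lem:reduction}(4). Put $\mathcal K=K_0(\cD^c(\sT))\otimes_{\bZ[G]}\cO$, and let $N$ be large. The dg-algebras $\ov\sT$ and $\ov{\sT^N}$ differ only in their grading, so they have the same simples. Lemma~\ref{lem:reduction}(4), Proposition~\ref{prop:formal} and Theorem~\ref{thm:webster} therefore give an isomorphism
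\[
\mathcal K\otimes_\cO\bQ(q)\cong M^N_\beta,\qquad [\sT e(\nu)]\mapsto v_\nu .
\]
By~\eqref{eq:braidfiber} and Theorem~\ref{thm:webster}(3), it intertwines $\bB_{s_a}$ with $\check R$. In particular $\mathcal K$ and $M_\beta$ have the same rank, by~\eqref{eq:spec}.

An element of a free $\cO$-module is zero if its specializations vanish for all large $N$. Applying this to $\mathcal K$ and to $M_\beta$, we see that for $c_\nu\in\cO$,
\[
\sum_\nu c_\nu[\sT e(\nu)]=0\quad\Longleftrightarrow\quad\sum_\nu c_\nu v_\nu=0 .
\]
The $v_\nu$ span $M_\beta$ and the ranks agree. So $[\sT e(\nu)]\mapsto v_\nu$ defines an isomorphism over $\bK$. The claim about $\F_i$ follows from $v_{\nu i}=F_iv_\nu$.

Finally, write the image of $v_\nu$ under $\check R$ on the factors $a$ and $a+1$ as $\sum c_{\nu'}v_{\nu'}$, with $c_{\nu'}\in\cO$. Then $[\sB_{s_a}e(\nu)]-\sum c_{\nu'}[\sT e(\nu')]$ specializes to zero for all large $N$, and so it is zero.
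\end{proof}

The comparison is stronger than an equality in the Grothendieck group. For a simple $L$, let $P_L^N$ be its projective cover over $T^N$.

\begin{cor}\label{cor:stable}
Let $b\in\Br_r$ and $\nu\in\Seq$. There are Laurent polynomials $m_{L,j}\in\bN_0[G]$, almost all zero, with the following property. For every large $N$, the $j$-th term of the minimal complex of projective $T^N$-modules representing $\bB_b^N(T^Ne(\nu))$ is the direct sum over $L$ of copies of $P^N_L$, with graded multiplicity $m_{L,j}|_{\lambda_\ell=q^{N(\ell)}}$.
\end{cor}

\begin{proof}
The multiplicities in a minimal complex are read off from the graded spaces of extensions into the simples. By Proposition~\ref{prop:formal} and~\eqref{eq:braidfiber}, these are the spaces $\Ext^j_{\ov\sT}(\ov{\sB_b}e(\nu),L)$, with the grading specialized. They are $G$-graded and do not depend on $N$. Their sum is finite-dimensional, because $\sB_be(\nu)$ is perfect.
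\end{proof}

Note that the bound $N(\ell)\geq k$ does not depend on the braid.

\section{The Lawrence representations}

From now on $\g=\slt$, there is a single symbol $\ell$, and all $r\geq2$ labels are equal to $\ell$. We write $\lambda=q^\ell$, and $\sT_k$ for the dg-algebra with $k$ black strands. It is bigraded by $q$ and $\lambda$, and the $\lambda$-degree counts the crossings between a black strand and a red one. Let $M=M(\ell)\otimes_\cO\bK$ be the generic Verma module, and let $(M^{\otimes r})_k$ be the $k$-th weight space of its tensor power.

\subsection{The Lawrence categories}

Since $\lambda$ is generic, we have a decomposition of representations of $\Br_r$,
\[
(M^{\otimes r})_k=\ker E\ \oplus\ F(M^{\otimes r})_{k-1}.
\]
The first summand is the Lawrence representation $L_{r,k}$ over $\bK$. This is proved in~\cite{JK} for $k=2$, and in~\cite{Koh,Mar} in general. Conventions for its two parameters differ by inversions in the literature. In ours, a generator $\sigma_a$ has eigenvalues $1$, $-\lambda^2$ and $\lambda^4q^{-2}$ on $L_{r,2}$ for $r\geq4$, so that the parameters of the LKB representation are $\lambda^2$ and $-q^{-2}$.

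\begin{defn}
Let $\cF_{r,k}\subset\cD^c(\sT_k)$ be the thick subcategory generated by $\F(\cD^c(\sT_{k-1}))$, with $\cF_{r,0}=0$. The \emph{Lawrence category} is the Verdier quotient
\[
\cL_{r,k}=\cD^c(\sT_k)/\cF_{r,k}.
\]
\end{defn}

\begin{thm}\label{thm:lawrence}
The braid group $\Br_r$ acts on the bigraded triangulated category $\cL_{r,k}$. The group $K_0(\cL_{r,k})$ is free of rank $\binom{r+k-2}{k}$ over $\bZ[q^{\pm1},\lambda^{\pm1}]$, and
\[
K_0(\cL_{r,k})\otimes\bK\cong L_{r,k}
\]
as representations of $\Br_r$. In particular, $\cL_{r,2}$ categorifies the LKB representation.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:F}, every $\bB_b$ preserves $\cF_{r,k}$. So the action of Theorem~\ref{thm:action} descends to the quotient.

We describe the indecomposable summands of $\sT_k$. If $\nu$ begins with a black letter, then $e(\nu)=d(\omega e(\nu))$, and $\sT_ke(\nu)$ is contractible. The other words correspond to the compositions $\bk=(k_1,\dots,k_r)$ of $k$ into non-negative parts, where $k_a$ is the number of black letters directly after the $a$-th red letter. The elements of positive $\lambda$-degree form a nilpotent ideal of $H_0(\sT_k)$. By Proposition~\ref{prop:basis}, the quotient by this ideal is
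\[
\prod_\bk\nh_{k_1}\otimes\dots\otimes\nh_{k_r},
\]
where $\nh_m$ is the nilHecke algebra. Each factor is a matrix algebra over a positively graded ring of partially symmetric polynomials. Let $\epsilon_\bk\in\sT_k$ be a homogeneous primitive idempotent of the factor indexed by $\bk$, and put $P_\bk=\sT_k\epsilon_\bk$. Then the $P_\bk$ are the indecomposable summands of $\sT_k$ up to shift. If $\nu$ corresponds to $\bk$, then $\sT_ke(\nu)$ is a direct sum of shifts of $P_\bk$.

It follows that $\cF_{r,k}$ is the thick subcategory generated by the shifts of the $P_\bk$ with $k_r\geq1$. These objects give a silting subcategory of $\cF_{r,k}$, so their classes span $K_0(\cF_{r,k})$, as in Lemma~\ref{lem:reduction}(4). Now use the exact sequence
\[
K_0(\cF_{r,k})\to K_0(\cD^c(\sT_k))\to K_0(\cL_{r,k})\to0 .
\]
It shows that $K_0(\cL_{r,k})$ is free on the classes of the $P_\bk$ with $k_r=0$, and there are $\binom{r+k-2}{k}$ of them. By Theorem~\ref{thm:cat}, the image of the first map spans $F(M^{\otimes r})_{k-1}$ over $\bK$. So the cokernel becomes $L_{r,k}$.
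\end{proof}

Since the LKB representation is faithful~\cite{Big,Kra}, we get the following.

\begin{cor}
No nontrivial braid acts on $\cL_{r,2}$ by a functor isomorphic to the identity. This is already visible on the Grothendieck group.
\end{cor}

\begin{exe}\label{ex:burau}
Let $r=2$ and $k=1$, and order the compositions as $(1,0)$, $(0,1)$. Let $C$ and $C_\sigma$ be the matrices of graded Euler characteristics of $\epsilon_\bk\sT_1\epsilon_{\bk'}$ and of $\epsilon_\bk\sB_{s_1}\epsilon_{\bk'}$. Each entry has one basis diagram without floating dot and one with a floating dot, up to adding dots. Counting crossings gives
\[
(1-q^2)C=\begin{pmatrix}1-\lambda^2&\lambda-\lambda^3\\ \lambda-\lambda^3&1-\lambda^4\end{pmatrix},\qquad
(1-q^2)C_\sigma=\begin{pmatrix}0&\lambda-\lambda^3\\ \lambda-\lambda^3&1-\lambda^4\end{pmatrix}.
\]
So $\sigma_1$ acts on the Grothendieck group by the Burau matrix
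\[
C^{-1}C_\sigma=\begin{pmatrix}-\lambda^2&0\\ \lambda&1\end{pmatrix}.
\]
\end{exe}

\begin{rem}
For generic weights the floating dots cannot be discarded. In Example~\ref{ex:burau}, the algebra $H_0(\sT_1)$ is the tensor product of $\Bbbk[x]$ with the path algebra of a cycle of length two, modulo the paths of length two. The module $H_0(\sB_{s_1})\epsilon_{(1,0)}$ is a copy of $\Bbbk[x]$ at one vertex, and it has infinite projective dimension. So the bimodule $H_0(\sB_{s_1})$ is not invertible.
\end{rem}

\subsection{Closed braids with generic color}\label{ssec:annular}

Taking Hochschild homology of a braiding bimodule is a familiar way to close up a braid in a solid torus, see for instance~\cite{AGW}. For $b\in\Br_r$ we define the triply graded vector space
\[
\cH_k(b)=\HH_*(\sT_k,\sB_b).
\]
For $N\in\bN_0$, we write $\cH^N_k(b)$ for the Hochschild homology of Webster's algebra $T^N$ with coefficients in his complex of bimodules for $b$. Here all $r$ strands are colored by the irreducible module of highest weight $N$.

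\begin{thm}\label{thm:annular}
\leavevmode
\begin{enumerate}
\item The space $\cH_k(b)$ depends only on the conjugacy class of $b$.
\item It is finite-dimensional in each $(q,\lambda)$-degree, and its graded Euler characteristic is
\[
\tr\bigl(b\mid(M^{\otimes r})_k\bigr)=\sum_{j=0}^k\tr(b\mid L_{r,j}).
\]
\item For every $N\in\bN_0$ there is a spectral sequence from $\cH_k(b)$, with the grading specialized by $\lambda=q^N$, which converges to $\cH_k^N(b)$.
\end{enumerate}
\end{thm}

\begin{proof}
Statement (1) follows from the trace property $\HH_*(X\lot Y)\cong\HH_*(Y\lot X)$.

For (2), put $\epsilon=\sum_\bk\epsilon_\bk$ and $S=\epsilon\sT_k\epsilon$. The module $\sT_k\epsilon$ generates $\cD(\sT_k)$, so $\cH_k(b)=\HH_*(S,\epsilon\sB_b\epsilon)$. Order the internal degrees lexicographically, comparing $\lambda$-degrees first. By the proof of Theorem~\ref{thm:lawrence} we have $S=S_0\oplus S_+$, where $S_0=\bigoplus_\bk\Bbbk\epsilon_\bk$, and $S_+$ is a dg-ideal lying in positive degrees.

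We compute with the reduced Hochschild complex relative to $S_0$, filtered by the number $j$ of tensor factors $S_+$. The homology of $\sB_b$ is finitely generated over $Z$, because $\sB_b$ is perfect. The $q$-degrees in $S_+$ are bounded below, and they are positive in $\lambda$-degree zero. So in a fixed internal degree the first page is finite-dimensional, and only finitely many $j$ contribute. Define the matrices $C$ and $C_b$ as in Example~\ref{ex:burau}. The Euler characteristic is then
\[
\sum_{j\geq0}(-1)^j\tr\bigl(C_b(C-1)^j\bigr)=\tr(C_bC^{-1}),
\]
computed in $\bZ(\!(q)\!)(\!(\lambda)\!)$. The matrix of $\bB_b$ in the basis $[P_\bk]$ is $C^{-1}C_b$. So (2) follows from Theorem~\ref{thm:cat} and the decomposition of $(M^{\otimes r})_k$.

For (3), adjoin a variable $z$ of degree $2\ell-2N$, which is positive in the lexicographic order. Let $\widetilde\sR=\bigoplus_w\widetilde\sB_w$ be the dg-algebra over $\Bbbk[z]$ obtained from Definition~\ref{def:R} with $t_{i\mu}(u)=zu^N$, and put $\widetilde\sT=\widetilde\sB_1$. It is bigraded, and it is free of finite rank over $Z[z]$ by Proposition~\ref{prop:basis}. It specializes to $\sR$ at $z=0$ and to $\sR^N$ at $z=1$. Its reduction over $Z[z]$ is $\ov\sR$. So the proof of Theorem~\ref{thm:action}, with $Z[z]$ in place of $Z$, shows that the $\widetilde\sB_w$ are invertible and perfect on both sides. We obtain a bimodule $\widetilde\sB_b$ whose derived specializations at $z=0$ and $z=1$ are $\sB_b$ and $\sB^N_b$.

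Choose a bounded below semifree resolution of $\widetilde\sB_b$ over $\widetilde\sT\otimes_{\Bbbk[z]}\widetilde\sT^{\mathrm{op}}$, with finitely many generators in each homological degree. Let $X$ be its tensor product with the diagonal bimodule. This is a complex of free $\Bbbk[z]$-modules. The quotient $X/zX$ computes $\cH_k(b)$, and $X/(z-1)X$ computes $\cH_k^N(b)$ by Proposition~\ref{prop:formal}. The $\lambda$-grading of $X$ induces a filtration of $X/(z-1)X$, with associated graded complex $X/zX$. In each homological degree, $X/zX$ is finitely generated over $Z$, so it meets only finitely many $\lambda$-degrees. Hence the filtration is finite in each homological degree, and its spectral sequence converges.
\end{proof}

\end{document}
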